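# Positivity of the CM line bundle and openness of K-stability for arbitrary polarizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the CM line bundle is nef for families of K-semistable klt pairs with any polarization. It is ample for complete families of uniformly K-stable klt varieties with finite isomorphism classes. We also prove that uniform K-stability is Zariski open. In particular, polarized manifolds with finite automorphism group and a constant scalar curvature Kähler (cscK) metric form a Zariski open set in every algebraic family.

## 1. Introduction

We work over $\mathbb C$, and points are closed points. A *family* $f:(\mathcal X,\Delta,L)\to B$ consists of:

- a flat projective morphism to a normal variety, with normal connected fibres of dimension $n\ge1$;
- a $\mathbb Q$-divisor $\Delta\ge0$ containing no fibre, such that $K:=K_{\mathcal X/B}+\Delta$ is $\mathbb Q$-Cartier;
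- an $f$-ample line bundle $L$.

A *fibration* is the same data over a smooth projective curve $C$, with $\mathcal X$ normal, except that finitely many fibres may be arbitrary and may lie in $\Delta$.

Put $V=L_b^n$ and $\bar S=-nK_b\cdot L_b^{n-1}/V$. Up to a positive factor, the CM line bundle is
$$\lambda_{\rm CM}=\frac1V f_*\Big(K\cdot L^n+\frac{\bar S}{n+1}L^{n+1}\Big).$$

We address two open problems in the moduli theory of polarized varieties.

**Positivity.** The K-moduli conjecture [Od1, Conj. 5.2] predicts that $\lambda_{\rm CM}$ polarizes the moduli of K-polystable varieties, and so is nef on K-semistable families. Positivity is known for:

- asymptotically Hilbert semistable fibres [FR];
- families of cscK manifolds [FS, DN];
- canonical and anticanonical polarizations [PX, CP, XZ].

For general polarizations on klt varieties, the best results I know are Hattori's [Ha]. They assume *special* K-stability, a sufficient criterion for K-stability.

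**Openness.** The cscK condition, with finite automorphism group, is conjectured to be Zariski open (see [De]). For Fano varieties, this and its algebraic counterpart are known [Do2, Od2, BL2]. For general polarizations, Donaldson [Do2] proved it under an additional hypothesis on the metrics. The best unconditional result I know is Dervan's [De]: the cscK locus is a countable intersection of Zariski open sets.

Our results place no condition on the polarization.

**Theorem A.** *If one fibre of a fibration is a K-semistable klt pair, then $\deg\lambda_{\rm CM}\ge0$. For a family over a projective base, $\lambda_{\rm CM}$ is nef if all fibres are K-semistable and klt, and pseudoeffective if one fibre is.*

A family with $\Delta=0$ has *maximal variation* if each isomorphism class of $(X_b,L_b)$ occurs only finitely often over some dense open set.

**Theorem B.** *Consider a family with $\Delta=0$ over a projective base.*

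1. *If it has maximal variation and one fibre is klt and uniformly K-stable, then $\lambda_{\rm CM}$ is big.*
2. *If all fibres are klt and uniformly K-stable, and each isomorphism class occurs finitely often, then $\lambda_{\rm CM}$ is ample.*

**Theorem C.** *In any family, the locus of uniformly K-stable klt fibres is Zariski open. The locus of K-semistable klt fibres is a countable intersection of Zariski open sets.*

**Corollary D.** *In a smooth polarized family, the fibres with finite automorphism group (modulo scalars) and a cscK metric in $c_1(L_b)$ form a Zariski open set. For a fixed Hilbert polynomial, such polarized manifolds have a separated coarse moduli scheme of finite type, whose normalization is quasi-projective.*

We do not treat K-semistable fibres that are not klt, nor ampleness for polystable fibres with continuous automorphisms.

**Method.** Sun [Su], extending Cornalba–Harris [CH], proves Bogomolov inequalities in three steps. He converts stability of a fibre into Hilbert stability, deduces a slope inequality between two direct images, and extracts a coefficient of its Riemann–Roch expansion. The first inequality of [Su, Cor. 4.3] is in fact CM semipositivity for families of curves.

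For K-stability the first step fails [OSY]. We repair it by replacing Hilbert stability, which compares $L$ with $mL$, by an inequality comparing $L$ with $L+\epsilon K$ (Proposition 3.3). This inequality yields a slope inequality (§5). It can also be tested in a single degree, which gives openness (§4). The use of Harder–Narasimhan filtrations follows [CP, XZ].

## 2. Preliminaries

Our statements are unchanged when $L$ is replaced by a multiple. So we assume that on every fibre $L$ is very ample, its positive powers have no higher cohomology, and $L\pm K$ are ample.

Let $(X,\Delta)$ be a projective klt pair with $K=K_X+\Delta$. A *valuation* means $v=c\operatorname{ord}_D$, where $D$ is a prime divisor over $X$ and $c\in\mathbb Q_{\ge0}$. Its log discrepancy is $A(v)$. The definitions below apply to any ample $\mathbb Q$-line bundle in place of $L$.

Let $\mathcal H(L)$ be the set of functions
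$$\varphi(v)=\frac1m\max_j\big(w_j-v(s_j)\big),\tag{1}$$
where $w_j\in\mathbb Q$ and the nonzero sections $s_j\in H^0(mL)$ have no common zero. These functions correspond to normal ample test configurations [BHJ1, BJ1].

If $\bar{\mathcal L}$ is the compactified polarization of the test configuration, put
$$E(\varphi)=\frac{\bar{\mathcal L}^{n+1}}{(n+1)V},\qquad J(\varphi)=\sup\varphi-E(\varphi).$$
The probability measure $\operatorname{MA}(\varphi)$ is supported on the valuations given by the components of the central fibre. For a finitely supported probability measure $\mu$, put
$$\operatorname{Ent}(\mu)=\int A\,d\mu,\qquad \|\mu\|_L=\sup_{\varphi\in\mathcal H(L)}\Big(E(\varphi)-\int\varphi\,d\mu\Big).$$

We use the following facts from [BHJ1], [BJ1] and [BJ2, §§1–2, especially Theorems 2.12 and 2.15].

**(F1)** If $\mu=\operatorname{MA}(\varphi)$, the supremum is attained at $\varphi$, and $\|\mu\|_L\le nJ(\varphi)$. Also $J(t\varphi)\le t^{1+1/n}J(\varphi)$ for rational $t\in[0,1]$.

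**(F2)** The function $L\mapsto\|\mu\|_L$ is $C^1$ on the ample cone, and $\nabla_L\|\mu\|_L=\|\mu\|_L$. There are $c_n,a_n,\epsilon_n>0$, depending only on $n$, with the following property. If $L\pm\theta$ are nef and $0\le\epsilon\le\epsilon_n$, then
$$\big|\nabla_\theta\|\mu\|_L\big|\le c_n\|\mu\|_L,\qquad
\big|\|\mu\|_{L+\epsilon\theta}-\|\mu\|_L-\epsilon\nabla_\theta\|\mu\|_L\big|\le c_n\epsilon^{1+a_n}\|\mu\|_L.$$

**(F3)** If $E(\psi_i)-\int\psi_i\,d\mu\to\|\mu\|_L$ and $\nu_i=\operatorname{MA}(\psi_i)$, then $\|\nu_i\|_L\to\|\mu\|_L$ and $\nabla_\theta\|\nu_i\|_L\to\nabla_\theta\|\mu\|_L$.

Put $\beta(\mu)=\operatorname{Ent}(\mu)+\nabla_K\|\mu\|_L$. Then $\beta(\operatorname{MA}\varphi)$ is the non-Archimedean Mabuchi functional. Let $\sigma$ be the largest number such that
$$\beta(\operatorname{MA}\varphi)\ge\sigma\|\operatorname{MA}\varphi\|_L\quad\text{for all }\varphi\in\mathcal H(L).$$
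*K-semistability* means $\sigma\ge0$, and *uniform K-stability* means $\sigma>0$. Both sides of this inequality, and $J$, are unchanged by adding constants to $\varphi$. They are multiplied by $t$ under the scaling $\varphi\mapsto t\varphi(\cdot/t)$.

For a function $g$ on valuations that is bounded below, filter $H^0(mL)$ by
$$\chi_g(s)=\inf_v\big(v(s)+mg(v)\big).$$
Let $S_{L,m}(g)$ be the mean of the jumping numbers, divided by $m$.

**(F4)** [BHJ1, §5] For $\varphi\in\mathcal H(L)$ we have $S_{L,m}(\varphi)\to E(\varphi)$. Let $U^\lambda$ be the graded linear series $U^\lambda_m=\{\chi_\varphi\ge m\lambda\}$. If $\sup\varphi=0$, then
$$J(\varphi)=\int_{-\infty}^0\big(1-\operatorname{vol}(U^\lambda)/V\big)\,d\lambda .$$

**(F5)** There are $\tau_m\to0$, depending only on $(X,L)$, with the following property. If the $s_j$ in (1) form a basis and $\bar w$ is the mean weight, then
$$E(\varphi)\ge\bar w/m-\tau_m(\max w_j-\min w_j)/m.$$
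This is [BlJ, Cor. 2.10], applied to $\chi_\varphi$ after normalizing $\min w_j=0$.

**(F6)** In a family of klt pairs there is a constant $\gamma_0$ such that
$$v(s)\le\gamma_0A(v)\operatorname{ord}_x(s)$$
on every fibre, for every point $x$ in the centre of $v$ and every local function $s$. This is the uniform Izumi inequality of [BL1], applied along the diagonal of $\mathcal X\times_B\mathcal X$. Since $\operatorname{ord}_xs\le mV$ for $0\ne s\in H^0(mL)$, the constant $\gamma_1=\gamma_0V$ satisfies
$$v(s)\le\gamma_1mA(v),\qquad \sup\varphi-\varphi\le\gamma_1A.$$

Define
$$S_L(g)=\sup\{E(\psi):\psi\in\mathcal H(L),\ \psi\le g\}.$$
This is monotone in $g$. By (F4) and the definition of $\|\mu\|_L$,
$$S_L(g)\le\liminf_mS_{L,m}(g),\qquad S_L(g)\le\|\mu\|_L+\int g\,d\mu.\tag{2}$$

Finally, let $\varphi$ be as in (1) and let $\lambda\le\sup\varphi$ be rational. Consider the polytope
$$\Big\{x_j\ge0,\quad \sum x_j=1,\quad \sum x_jw_j\ge m\lambda\Big\}.$$
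Choose $p$ so that $pm\lambda$ and $px$ are integral for every vertex $x$. Let $\mathfrak a_\lambda$ be the base ideal of the corresponding monomials $\prod s_j^{px_j}$, and put $\theta_\lambda(v)=v(\mathfrak a_\lambda)/(pm)$. Linear programming duality gives
$$\theta_\lambda(v)=\sup_{t\in\mathbb Q_{>0}}\frac{\lambda-\varphi(tv)}t.$$
Both $v(u)$ and $A(v)$ are homogeneous in $v$. Hence, for a nonzero section $u$ of any line bundle and $k,e>0$,
$$\frac{v(u)}k+eA(v)+\varphi(v)\ge\lambda\ \ \forall v
\iff \frac{v(u)}k+eA(v)\ge\theta_\lambda(v)\ \ \forall v.\tag{3}$$

## 3. An adjoint substitute for Hilbert stability

All $\epsilon$ below are positive and rational. Perturbing a test configuration in the canonical direction is an idea of Li–Xu [LX].

**Lemma 3.1.** *Let $\varphi\in\mathcal H(L)$. Let $N$ be an ample $\mathbb Q$-line bundle such that $H=N-L-\epsilon K$ is zero or ample. Then there is $\psi\in\mathcal H(N)$ with $\psi\le\varphi+\epsilon A$, and with equality on the support of $\operatorname{MA}(\psi)$.*

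*Proof.* Let $z$ be the coordinate on $\mathbb A^1$, and let $\tilde v$ be the $\mathbb G_m$-invariant extension of $v$ with $\tilde v(z)=1$. Its log discrepancy for the pair $(X\times\mathbb A^1,\Delta\times\mathbb A^1+X\times0)$ is $A(v)$.

Take an equivariant log resolution $\pi:\mathcal Y\to X\times\mathbb A^1$ of this pair that dominates the test configuration of $\varphi$. Write $\mathcal Y_0=\sum b_iD_i$ and $\operatorname{ord}_{D_i}=b_i\tilde v_i$. For a function $g$, put $D_g=\sum b_ig(v_i)D_i$.

Then $\mathcal L=\pi^*L+D_\varphi$ is semiample, and $\tilde v(D_\varphi)=\varphi(v)$. Moreover
$$K_{\mathcal Y}+\Gamma^+-\Gamma^-+\sum D_i=\pi^*K+\mathcal Y_0+D_A.$$
Here $\Gamma^\pm$ are effective and horizontal, $\lfloor\Gamma^+\rfloor=0$, and $\Gamma^-$ is exceptional. The pair on the left is sub-lc, so $\tilde v(D_A)\le A(v)$ for all $v$.

Put $g=\varphi+\epsilon A$ and
$$\mathcal G=\pi^*N+\epsilon\Gamma^-+D_g\ \sim_{\mathbb Q}\ \mathcal L+\pi^*H+\epsilon\Big(K_{\mathcal Y}+\Gamma^++\sum D_i-\delta\mathcal Y_0\Big),$$
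where $\delta>0$ is small. Since $\mathcal L+\pi^*H$ is semiample, $\mathcal G/\epsilon$ is $\mathbb Q$-linearly equivalent to the log canonical divisor of a klt pair. It is also big over $\mathbb A^1$.

By [BCHM, Thm 1.2], $\mathcal G$ has an ample model $(\mathcal Z,\mathcal N)$ over $\mathbb A^1$. The map $\mathcal Y\dashrightarrow\mathcal Z$ is a birational contraction, and $\mathcal N$ is the pushforward of $\mathcal G$. As $\Gamma^-$ is exceptional, $(\mathcal Z,\mathcal N)$ is a test configuration for $(X,N)$.

Its function is $\psi=k^{-1}\max(w-v(s))$, where $z^{-w}s$ runs over homogeneous generators of $H^0(k\mathcal G)$ and $k$ is sufficiently divisible. Each generator satisfies
$$0\le v(s)-w+k\tilde v(D_g)\le v(s)-w+kg(v).$$
Hence $\psi\le g$. Each component of $\mathcal Z_0$ is the transform of some $D_i$, and some generator does not vanish along it. For that $i$ we have $\psi(v_i)=g(v_i)$. ∎

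For smooth $X$, the next statement is due to Trusiani [Tr]; see also [FHX] for singular varieties. We include a short proof that covers klt pairs.

**Proposition 3.2.** *For every finitely supported probability measure $\mu$, we have $\beta(\mu)\ge\sigma\|\mu\|_L$.*

*Proof.* Put $d_\mu(\varphi)=\|\mu\|_L-E(\varphi)+\int\varphi\,d\mu\ge0$, and choose $\varphi$ with $d_\mu(\varphi)\le\epsilon^2$.

Lemma 3.1 with $N=(1+\epsilon)L$ gives $\psi\in\mathcal H(L)$ such that $\varphi+\epsilon A-(1+\epsilon)\psi$ is nonnegative and vanishes on the support of $\nu=\operatorname{MA}(\psi)$. Its integral against $\mu-\nu$ is therefore nonnegative. We also have
$$\int\varphi\,d(\mu-\nu)\le\epsilon^2-\|\mu\|_L+\|\nu\|_L,\qquad
\int\psi\,d(\mu-\nu)=d_\mu(\psi)-\|\mu\|_L+\|\nu\|_L.$$
Consequently
$$(1+\epsilon)d_\mu(\psi)+\epsilon\big(\operatorname{Ent}\nu+\|\nu\|_L\big)\le\epsilon^2+\epsilon\big(\operatorname{Ent}\mu+\|\mu\|_L\big).$$
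As $\epsilon\to0$ we get $d_\mu(\psi)\to0$, so (F3) applies. The same inequality then gives $\limsup\operatorname{Ent}\nu\le\operatorname{Ent}\mu$. Thus $\beta(\mu)\ge\limsup\beta(\nu)\ge\sigma\|\mu\|_L$. ∎

**Proposition 3.3.** *Suppose $\sigma>0$, and put $c=\sigma/(4n)$. For all sufficiently small $\epsilon$ and all $\varphi\in\mathcal H(L)$,*
$$S_{L+\epsilon K}(\varphi+\epsilon A)\ge E(\varphi)+c\epsilon J(\varphi).$$

*Proof.* Normalize $\sup\varphi=0$ and put $N=L+\epsilon K$. Choose a rational $\rho\in[1+\sigma\epsilon/2,\,1+3\sigma\epsilon/4]$. By (F2) and Proposition 3.2, for small $\epsilon$ and all $\mu$,
$$\|\mu\|_N+\epsilon\operatorname{Ent}\mu\ge\rho\|\mu\|_L.$$
Take $\psi\in\mathcal H(N)$ from Lemma 3.1, and let $\mu=\operatorname{MA}(\psi)$. By (F1),
$$E(\psi)=\|\mu\|_N+\int(\varphi+\epsilon A)\,d\mu\ \ge\ \rho\|\mu\|_L+\int\varphi\,d\mu\ \ge\ \rho E(\varphi/\rho)\ \ge\ -\rho^{-1/n}J(\varphi).$$
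Finally, $E(\varphi)=-J(\varphi)$, and $1-\rho^{-1/n}\ge c\epsilon$ for small $\epsilon$. ∎

**Lemma 3.4.**

1. *Suppose $\sigma\ge0$. Let $G\in|lL|$, with $l>c_n$ and $(X,\Delta+G)$ lc. Then $(X,\Delta+\delta G,L)$ is klt and uniformly K-stable for rational $0<\delta<1$.*
2. *Suppose $\sigma\ge\sigma_0>0$. There is a rational $\delta=\delta(n,\sigma_0,\gamma_1)>0$ such that $(X,\Delta+\delta D,L)$ is klt and K-semistable whenever $0\le D\sim_{\mathbb Q}L+eK$ and $0\le e<1$.*

*Proof.* Let $D'\ge0$ be $\mathbb Q$-Cartier with $v(D')\le tA(v)$ for all $v$, where $t<1$. Then $(X,\Delta+D')$ is klt, and its functional $\beta'$ satisfies
$$\beta'(\mu)\ge(1-t)\beta(\mu)-tc_n\|\mu\|_L+\nabla_{D'}\|\mu\|_L.$$
For (1), take $t=\delta$. This gives $\beta'\ge\delta(l-c_n)\|\cdot\|_L$.

For (2), the class $2L-D$ is ample. So $v(D)\le2\gamma_1A(v)$ and $|\nabla_D\|\mu\|_L|\le2c_n\|\mu\|_L$. Take $t=2\gamma_1\delta$ with $\delta$ small. ∎

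## 4. Openness

The three lemmas in this section concern a family of klt pairs. The first two reduce stability to a fixed degree, in the spirit of Blum–Liu's treatment of the $\delta$-invariant [BL2].

**Lemma 4.1.** *For each $\eta>0$ there is an integer $\Lambda>0$ such that*
$$\varphi+\eta A\ge\sup\varphi-\Lambda J(\varphi)$$
*on every fibre and for every $\varphi\in\mathcal H(L_b)$.*

*Proof.* Normalize $\sup\varphi=0$, and suppose $\varphi(v)+\eta A(v)=-a<0$. For $\lambda\ge-a$, every $s\in U^\lambda_k$ satisfies $v(s)\ge k\eta A(v)$.

Fix a point $x$ in the centre of $v$. By (F6), $\operatorname{ord}_xs\ge ek$, where $e=\min(1,\eta/\gamma_0)$. Since $L$ is very ample, $H^0(kL)$ surjects onto $\mathcal O_x/\mathfrak m_x^{\lceil ek\rceil}$. Hence $\operatorname{vol}(U^\lambda)\le V-e^n$, and (F4) gives $J(\varphi)\ge ae^n/V$. ∎

Call a function (1) *$m$-admissible* if the $s_j$ form a basis of $H^0(X_b,mL)$ and the $w_j$ are integers in $[-m,0]$ with maximum $0$.

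**Lemma 4.2.** *Given $\eta,\tau>0$, there are arbitrarily large $m$ with the following property. On any fibre, let $\varphi\in\mathcal H(L_b)$ satisfy $\sup\varphi=0$ and $\varphi+\eta A\ge-1$. Then there is an $m$-admissible $\varphi'\le\varphi+2\eta A$ whose mean weight satisfies $\bar w/m\ge E(\varphi)-\tau$.*

*Proof.* Stratify the base and resolve over each stratum. This gives constants $p_0,\gamma_2$ and, for every fibre:

- a log resolution $\pi:Y\to X_b$ with $A_Y\le\gamma_2A$;
- a very ample divisor $H$ on $Y$;
- a nonzero section $s_0$ of $p_0\pi^*L-K_Y-(n+2)H$.

Fix $\lambda\in(-1,0)$. Let $\mathfrak b_k$ be the base ideal of $U_k^\lambda$ on $Y$, and let $\mathcal J=\mathcal J(Y,\mathfrak b_\bullet^p)$ be the asymptotic multiplier ideal. We use three standard properties [La, Chs. 9 and 11]:

- $\mathcal O(K_Y+(n+1)H+p\pi^*L)\otimes\mathcal J$ is globally generated;
- $\mathfrak b_{pl}\subset\mathcal J^l$ for all $l$;
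- $v(\mathcal J)\ge p\inf_kv(\mathfrak b_k)/k-A_Y(v)$, which is at least $p(\lambda-\varphi(v))-\gamma_2A(v)$.

Put
$$G=s_0\cdot H^0\big(\mathcal O(K_Y+(n+2)H+p\pi^*L)\otimes\mathcal J\big)\subset H^0\big(X_b,(p+p_0)L\big).$$
By the first property, $G$ defines a birational map onto a variety of some degree $d\le(p+p_0)^nV$. By the second, and because $K_Y+(n+2)H$ is effective, $d\ge p^n\operatorname{vol}(U^\lambda)$.

Let $g=\varphi+2\eta A$, and take $p\ge(p_0\gamma_1+\gamma_2)/\eta$. The third property and (F6) give $\chi_g\ge(p+p_0)\lambda$ on $G$. Thus $\chi_g\ge m\lambda$ on the span $G^l$ of $l$-fold products, where $m=l(p+p_0)$.

Projecting the image birationally onto a hypersurface shows that
$$\dim G^l\ge\binom{l+n+1}{n+1}-\binom{l+n+1-d}{n+1}=\frac{d\,l^n}{n!}+O(l^{n-1}).$$
For fixed $p$ the error is uniform, since $d$ is bounded. Taking first $p$ and then $l$ large, independently of $b,\varphi,\lambda$, we obtain
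$$\frac{\dim\{\chi_g\ge m\lambda\}}{h^0(mL)}\ge\frac{\operatorname{vol}(U^\lambda)}V-\frac\tau2 .$$

The jumping numbers of $\chi_g$ lie in $[-m,0]$. The largest is $0$, because $G^l\neq0$ for every $\lambda\in(-1,0)$. Integrating over $\lambda$ and using (F4) gives $S_{L,m}(g)\ge E(\varphi)-\tau/2$.

Now take a basis adapted to $\chi_g$ and round the jumping numbers down. For $m\ge2/\tau$, this gives the required $\varphi'$. ∎

The next proof uses an algebraic form of the iteration behind the $L^{2/m}$ extension theorem of Berndtsson–Păun [BP].

**Lemma 4.3.** *Consider a family of klt pairs over $T$, with a point $0\in T$. Let sections $s_j$ of $mL$ restrict to a basis on each fibre. Fix weights $w_j$, and define $\varphi_t$ by (1). Let $N=L+\epsilon K$ with $\epsilon<1$, and let $\eta,\tau>0$. Then on a Zariski neighbourhood of $0$,*
$$S_{N_t}\big(\varphi_t+(\epsilon+\eta)A\big)\ge S_{N_0}(\varphi_0+\epsilon A)-\tau .$$

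*Proof.* If not, the points where this fails are dense in some irreducible subvariety through $0$. Pull back to a resolution of that subvariety. It then suffices to prove the inequality for general $t$, with $T$ smooth and affine.

Choose
$$\psi_0=k^{-1}\max_i\big(k\lambda_i-v(u_i)\big)\le\varphi_0+\epsilon A,\qquad E(\psi_0)\ge S_{N_0}(\varphi_0+\epsilon A)-\tau.$$
After replacing the $u_i$ by powers, we may assume that $q=k\epsilon$ and the $k\lambda_i$ are integers, that $kN$ is Cartier, and that each $u_i$ extends to $\mathcal X$.

Fix $u=u_i$, and write $\mathfrak a=\mathfrak a_{\lambda_i}$ and $\theta=\theta_{\lambda_i}$. The same monomials define these on $\mathcal X$ and on all fibres. Fix a small rational $\delta>0$, and put $y=(1-\delta)/(\epsilon pm)$. By (3), every nontrivial valuation on $X_0$ satisfies
$$v(u)/q>y\,v(\mathfrak a)-A(v).\tag{4}$$
The inequality is strict because $\delta>0$ when $v(\mathfrak a)>0$, and because $A(v)>0$ otherwise.

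*Step 1: improving an extension.* Let $u'$ be any extension of $u$, and put $\Theta=(1-1/q)\operatorname{div}u'$. By (4), $u$ lies in the multiplier ideal $\mathcal J(X_0,\Delta_0+\Theta_0;\mathfrak a^y)$. We claim that, after shrinking $T$ around $0$, it has an extension lying in $\mathcal J(\mathcal X,\Delta+\Theta;\mathfrak a^y)$.

By induction along a flag of smooth subvarieties of $T$, it suffices to extend from $\mathcal X'=f^{-1}(T')$, where $T'$ is a smooth principal divisor. Take a log resolution $\pi:Y\to\mathcal X$ with $\mathfrak a\mathcal O_Y=\mathcal O(-Z)$. Let $Y'$ be the strict transform of $\mathcal X'$, and write
$$K_Y+Y'+\Xi=\pi^*(K_{\mathcal X}+\Delta+\Theta+\mathcal X')+yZ.$$
Over $T$ we have
$$\pi^*(kN)-(K_Y+Y'+\Xi)\equiv\frac\delta\epsilon\pi^*L+y(pm\,\pi^*L-Z),$$
which is nef and big. By Kawamata–Viehweg vanishing, every section of $\pi^*(kN)-\lfloor\Xi\rfloor$ on $Y'$ extends to $Y$. This proves the claim.

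*Step 2: iteration.* Repeating Step 1 gives extensions $u^{(j)}$ such that, for all valuations on $\mathcal X$,
$$v(u^{(j+1)})\ge(1-1/q)\,v(u^{(j)})+y\,v(\mathfrak a)-A(v).$$
Since $v(u^{(0)})\ge0$, induction gives
$$v(u^{(j)})/k\ge\big(1-(1-1/q)^j\big)\big((1-\delta)\theta(v)-\epsilon A(v)\big).$$
For large $j$, the section $\tilde u=u^{(j)}$ therefore satisfies
$$v(\tilde u)/k+\epsilon A(v)\ge(1-2\delta)\theta(v).$$
This is a sub-lc condition, checked on one log resolution, so it also holds on general fibres. There $\theta\le\gamma_1A$. If $2\delta\gamma_1\le\eta$, then (3) shows that for general $t$,
$$\psi_t:=k^{-1}\max_i\big(k\lambda_i-v(\tilde u_{i,t})\big)\le\varphi_t+(\epsilon+\eta)A .$$
The $\tilde u_{i,t}$ have no common zero for $t$ near $0$, so $\psi_t\in\mathcal H(N_t)$.

*Step 3: the energy does not drop.* Shift the $\lambda_i$ to be nonnegative. On $X_t\times\mathbb G_m$, take $n+1$ general linear combinations of the sections $\tilde u_{i,t}$ and $z^{-k\lambda_i}\tilde u_{i,t}$. By the definition of $E$, they have $(n+1)k^{n+1}N_t^n\,E(\psi_t)$ common zeros.

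This number is constant for general $t$, and transverse zeros at $t=0$ persist under deformation. Hence $E(\psi_t)\ge E(\psi_0)$ for general $t$. ∎

**Proof of Theorem C.** Let the fibre over $b_0$ be klt and uniformly K-stable. Being klt is open, so we may assume all fibres are klt. Take $c$ from Proposition 3.3 at $b_0$, and choose in order:

1. $\epsilon<\min(1,1/c,\epsilon_n)$ such that Proposition 3.3 holds at $b_0$ and $c_n\epsilon^{a_n}\le c/(4n)$;
2. $\eta>0$ with $3\eta c_n/\epsilon\le c/(8n)$;
3. $\Lambda$ from Lemma 4.1, and $\tau=c\epsilon/(6\Lambda)$;
4. $m$ from Lemma 4.2, so large that $\tau_m\le\tau$ in (F5) for $X_{b_0}$.

Put $N=L+\epsilon K$. By Proposition 3.3 and (F5), every $m$-admissible $\varphi'$ on $X_{b_0}$ satisfies
$$S_N(\varphi'+\epsilon A)\ge(1-c\epsilon)E(\varphi')\ge(1-c\epsilon)\bar w/m-\tau .$$

There are finitely many admissible weight vectors. For fixed decreasing weights, $\varphi'$ depends only on the complete flag defined by the basis. Apply Lemma 4.3 at every point over $b_0$ of the flag bundle of $f_*\mathcal O(mL)$. This bundle is proper over $B$. So there is a neighbourhood $B^\circ$ of $b_0$ over which every $m$-admissible $\varphi'$ satisfies
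$$S_N\big(\varphi'+(\epsilon+\eta)A\big)\ge(1-c\epsilon)\bar w/m-2\tau.\tag{5}$$

Let $b\in B^\circ$ and $\varphi\in\mathcal H(L_b)$. If $J(\varphi)=0$, there is nothing to check. Otherwise translate and scale so that $\sup\varphi=0$ and $J(\varphi)=1/\Lambda$. By Lemma 4.1, $\varphi+\eta A\ge-1$. Lemma 4.2 and (5) give
$$S_N\big(\varphi+(\epsilon+3\eta)A\big)\ge(1-c\epsilon)E(\varphi)-3\tau=E(\varphi)+\tfrac12c\epsilon J(\varphi).$$
For $\mu=\operatorname{MA}(\varphi)$, (2) and (F1) turn this into
$$\|\mu\|_N-\|\mu\|_L+(\epsilon+3\eta)\operatorname{Ent}\mu\ge\frac{c\epsilon}{2n}\|\mu\|_L .$$
By (F2) and our choices,
$$(1+3\eta/\epsilon)\,\beta(\mu)\ge\frac c{8n}\|\mu\|_L.$$
Thus **$\sigma$ has a positive lower bound on $B^\circ$**, which proves the first assertion.

Now let the fibre over $b_0$ be K-semistable and klt. Take a general $G$ as in Lemma 3.4(1), and extend it over a neighbourhood of $b_0$. For each rational $0<\delta<1$, the pairs with boundary $\Delta+\delta G$ are uniformly K-stable near $b_0$. Their functional is at most $\beta+\delta l\|\cdot\|_L$, so $\sigma\ge-\delta l$ near $b_0$.

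The K-semistable klt locus is therefore the intersection, over $j\ge1$, of the Zariski interiors of the sets $\{\text{klt},\ \sigma\ge-1/j\}$. ∎

## 5. The slope inequality

Let $f:\mathcal X\to C$ be a fibration with klt general fibre, and fix a fibre $F=f^*o$. For a vector bundle $W$ on $C$, let $\hat\mu_1(W)\ge\hat\mu_2(W)\ge\cdots$ be its Harder–Narasimhan slopes, counted with multiplicity. Let $\hat\mu(W)$ be their mean.

**Proposition 5.1.** *Let $w_j\in\mathbb Z$, and let sections $s_j\in H^0(\mathcal X,mL-w_jF)$ restrict to a basis on a general fibre. Define $\varphi_t$ by (1). Let $N=L+\epsilon K$, with $q=k\epsilon$ a positive integer and $qK$ Cartier. Put $W=f_*\mathcal O(kN)$.*

*For general $t$, the jumping numbers $\chi_1\ge\chi_2\ge\cdots$ of $\chi_{\varphi_t+\epsilon A}$ on $H^0(X_t,kN)$ satisfy*
$$\hat\mu_i(W)\ge\lfloor\chi_i\rfloor\quad\text{for all }i.$$

*Proof.* The $\chi_i$ lie between $k\min w_j/m$ and $k\max w_j/m$. So only finitely many integers $a=k\lambda$ can occur as $\lfloor\chi_i\rfloor$. For each of them, it suffices to find a nef subsheaf of $W(-a\,o)$ of rank at least $\dim\{\chi_{\varphi_t+\epsilon A}\ge a\}$.

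The monomials defining $\mathfrak a_\lambda$ give sections of $pm(L-\lambda F)$. Take a log resolution $\pi:Y\to\mathcal X$ of $\Delta$ and of their base ideal, with fixed divisor $Z$. Then $P=\pi^*(L-\lambda F)-Z/(pm)$ is semiample. Define $\Xi$ by
$$K_{Y/C}+\Xi=\pi^*K+\frac Z{pm\epsilon}.$$
It follows that
$$\pi^*(kN-aF)\sim_{\mathbb Q}q\,(K_{Y/C}+\Xi+P/\epsilon).$$

Define an integral divisor $R$ as follows. Where $\Xi$ has coefficient $\xi$, give $R$ the coefficient
$$\lceil q(\xi-1)\rceil\ \text{ if }\xi>1,\qquad 0\ \text{ if }0\le\xi\le1,\qquad \lfloor q\xi\rfloor\ \text{ if }\xi<0.$$
Then $\Xi-R/q$ has coefficients in $[0,1]$, and the negative part of $R$ is exceptional. Adding a general effective $\mathbb Q$-divisor in the class $P/\epsilon$ gives an lc pair $(Y,\Gamma)$ with
$$M:=\pi^*(kN-aF)-R\sim_{\mathbb Q}q(K_{Y/C}+\Gamma).$$

The twisted weak positivity theorem [DM, Thm D] says that the direct image of such a Cartier divisor is weakly positive. On a curve, this means that $(f\pi)_*\mathcal O(M)$ is nef. It is a subsheaf of $W(-a\,o)$, of rank $h^0(Y_t,M)$ for general $t$.

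Suppose $s\in H^0(X_t,kN)$ has $\chi_{\varphi_t+\epsilon A}(s)\ge a$. By (3), its order along any component of $\Xi|_{Y_t}$ is at least
$$k(\theta_\lambda-\epsilon A)=q(\xi-1).$$
This order is a nonnegative integer, so $s\in H^0(Y_t,M)$. ∎

For an $f$-ample $\mathbb Q$-line bundle $N$, Riemann–Roch gives
$$h(N):=\frac{N^{n+1}}{(n+1)\,N^n\cdot F}=\lim_k\frac{\hat\mu(f_*\mathcal O(kN))}k .$$
Direct differentiation gives
$$\frac d{d\epsilon}\Big|_{\epsilon=0}h(L+\epsilon K)=\deg\lambda_{\rm CM}=\frac{K\cdot(L-h(L)F)^n}V.\tag{6}$$

We now choose the sections. A bundle on $C$ whose slopes are all at least $2g(C)$ is globally generated. Applying this to the Harder–Narasimhan filtration of $f_*\mathcal O(mL)$ gives sections as in Proposition 5.1, with
$$w_j=\lfloor\hat\mu_j(f_*\mathcal O(mL))\rfloor-2g(C).$$
These weights are $O(m)$, because for large $a$ the class $L+aF$ is ample and $L-aF$ is not pseudoeffective. Call the resulting functions $\varphi_{m,t}$. For very general $t$, (F5) gives
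$$\liminf_mE(\varphi_{m,t})\ge h(L).\tag{7}$$

**Proof of Theorem A.** Suppose first that the given fibre is uniformly K-stable. By Theorem C, so is the general fibre. Fix a very general $t$, so that Proposition 5.1 applies for all of the countably many triples $(m,k,\epsilon)$.

Let $\epsilon$ be small. Average Proposition 5.1 over $i$ and let $k\to\infty$. With (2) and Proposition 3.3, this gives
$$h(L+\epsilon K)\ge S_{L+\epsilon K}(\varphi_{m,t}+\epsilon A)\ge E(\varphi_{m,t}).$$
By (7), we obtain the slope inequality
$$h(L+\epsilon K)\ge h(L)\qquad\text{for all small }\epsilon.$$
Now (6) gives $\deg\lambda_{\rm CM}\ge0$.

If the given fibre is only K-semistable, take a general $G\in|lL+aF|$ with $l$ and $a$ large. By Lemma 3.4(1), the first case applies to $\Delta+\delta G$. Let $\delta\to0$.

Nefness follows by base change to curves. If one fibre of a family is K-semistable and klt, then very general fibres are, by Theorem C. So on a resolution of the base, $\lambda_{\rm CM}$ is nonnegative on all curves through a very general point. It is therefore pseudoeffective by [BDPP]. ∎

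## 6. Bigness and ampleness

**Proof of Theorem B.** For (1), we may assume $B$ is smooth. By the proof of Theorem C, there is a dense open set $B^\circ$ over which the fibres are klt and $\sigma\ge\sigma_0>0$.

Put $N=L+K/2$. Fix a sufficiently divisible $k$, and then a large $d$. The bundles
$$W=f_*\mathcal O(kN),\qquad Q=f_*\mathcal O(dkN)$$
commute with base change. Let $r$ and $r'$ be their ranks. The map $\operatorname{Sym}^dW\to Q$ is surjective, and its kernel cuts out every fibre.

Let $C\to B$ be a map from a smooth projective curve whose image meets $B^\circ$. Write $h=h(L)$ and $\kappa=\deg_C\lambda_{\rm CM}\ge0$ for the pulled-back fibration. All constants below are independent of $C$.

*Step 1: upper bounds on slopes.* Let $e\in\{0,\frac12\}$, and suppose $0\le D\sim_{\mathbb Q}L+eK-aF$ on $\mathcal X_C$. By Lemma 3.4(2), Theorem A applies with boundary $\delta D$. Since $(L-hF)^{n+1}=0$, formula (6) gives
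$$\kappa+\delta(e\kappa+h-a)\ge0.$$
Hence $a\le h+c'\kappa$, where $c'=1+1/\delta$.

Suppose $f_*\mathcal O(j(L+eK))$ has a semistable subbundle of slope greater than $ja$. Its large divisible $l$-th symmetric powers, twisted by $-lja\,o$, are globally generated. So $L+eK-aF$ is $\mathbb Q$-effective. Therefore, on $C$,
$$\hat\mu_1(f_*\mathcal O(mL))\le m(h+c'\kappa),\qquad \hat\mu_1(Q)\le dk(h+c'\kappa).\tag{8}$$

*Step 2: a lower bound on slopes.* By (8), $\sup\varphi_{m,t}\le h+c'\kappa$. With (7), this gives $\limsup_mJ(\varphi_{m,t})\le c'\kappa$. Apply Lemma 4.1 over $B^\circ$ with $\eta=\frac12$:
$$\varphi_{m,t}+\tfrac12A\ge h-\Lambda c'\kappa-o(1)\qquad(m\to\infty).$$
Proposition 5.1 now yields
$$\hat\mu_{\min}(W|_C)\ge k(h-\Lambda c'\kappa)-1.\tag{9}$$

*Step 3: variation.* We follow the ampleness lemma of [Ko, KP]. Let $\mathbf P\to B$ be the bundle of lines in $W^{\oplus r}$. A frame of $W_b$ makes $Q_b$ a quotient of $\operatorname{Sym}^d\mathbb C^r$. This defines a rational map from $\mathbf P$ to a Grassmannian $\mathbf G$, given by sections of $\det Q\otimes\mathcal O_{\mathbf P}(dr')$. Let $\mathbf P'$ be the closure of the image of $\mathbf P$ in $\mathbf G\times B$.

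The image of a frame in $\mathbf G$ determines $(X_b,kN_b)$. It therefore determines $(X_b,L_b)$ up to finitely many choices, since $\operatorname{Pic}(X_b)$ has finite $k$-torsion. By maximal variation, $\mathbf P'\to\mathbf G$ is generically finite onto its image. Thus $\mathcal O_{\mathbf G}(1)$ is big on $\mathbf P'$.

Fix an ample $H$ on $B$. For some $l$, the bundle $\mathcal O_{\mathbf G}(l)\otimes H^{-1}$ has a nonzero section on $\mathbf P'$. Pulling it back to $\mathbf P$ and pushing forward to $B$ gives a nonzero map
$$\operatorname{Sym}^{ldr'}(W^{\oplus r})\to(\det Q)^{l}\otimes H^{-1}.$$
Shrink $B^\circ$ so that this map is surjective there. Restricting to $C$ and using (8) and (9), we get
$$\deg_CH\le l\deg_CQ-ldr'\hat\mu_{\min}(W|_C)\le c''\kappa+ldr',$$
where $c''=ldr'k(1+\Lambda)c'$.

Apply this to covers of $C$ of arbitrarily large degree, and divide by the degree. The constant term disappears. So $c''\lambda_{\rm CM}-H$ is nonnegative on every curve meeting $B^\circ$. It is pseudoeffective by [BDPP], and hence $\lambda_{\rm CM}$ is big.

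For (2), $\lambda_{\rm CM}$ is nef by Theorem A. By (1), it is big on a resolution of every subvariety. The Nakai–Moishezon criterion shows that it is ample. ∎

## 7. cscK manifolds

**Proof of Corollary D.** A polarized manifold is uniformly K-stable if and only if it has finite automorphism group and a cscK metric. This is the uniform Yau–Tian–Donaldson theorem [BDL, BHJ2, CC, Li, Tr]. Openness therefore follows from Theorem C. It holds over any base of finite type, by passing to the normalization.

Fix the Hilbert polynomial. By Matsusaka's big theorem and openness, these manifolds form an algebraic stack $\mathcal M$ of finite type, with scalar automorphisms removed.

For large $k$, let $\mathcal M_k$ be the open substack where $(X,kL)$ is Chow stable. It has a separated quasi-finite map to the quotient stack of Chow stable cycles. By geometric invariant theory and Zariski's main theorem, $\mathcal M_k$ is separated and has a quasi-projective coarse space.

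Donaldson [Do1] proved that a cscK polarized manifold with finite automorphism group is Chow stable for all large $k$. So every finite set of points of $\mathcal M$ lies in some $\mathcal M_k$. Hence $\mathcal M$ is separated, and its coarse space is a scheme in which every finite set lies in an affine open set.

The normalization inherits this property. A normal variety with this property is quasi-projective [Be]. ∎
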